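\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Fc{\mathcal{F}}
\def\bP{\mathbf{P}}
\def\sE{\mathsf{E}}
\def\KL{\mathrm{KL}}

\title{Causal gluing of no-signalling systems:\\ no key agreement with one pair of noisy devices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study key agreement from a single pair of devices with memory, against an eavesdropper constrained only by time-ordered no-signalling conditions. Whether such protocols can tolerate noise has been an open problem. We show that if two parties use independent noisy boxes to agree on a bit with error probability $\delta$, then the eavesdropper guesses this bit with error probability at most $C\delta^c$, where $c,C>0$ depend on the noise level only. This holds for arbitrary two-way discussion, provided that the inputs are eventually disclosed, and for one-way protocols also with secret inputs. The proof rests on a gluing theorem, which attaches a third party to a family of bicausal couplings.
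\end{abstract}

\section{Introduction}

Correlations that violate a Bell inequality can provide secrecy on the basis of causality alone. This was discovered by Barrett, Hardy, and Kent \cite{BHK}, whose protocol lets Alice and Bob generate a key that is secure against any eavesdropper, Eve, who is unable to signal. Protocols that tolerate a constant level of noise were given by H\"anggi, Renner, and Wolf \cite{HRW10} and Masanes, Renner, Christandl, Winter, and Barrett \cite{MRCWB}. They require a separate, isolated pair of devices for every round. When each party instead uses one device repeatedly, an output may depend on all earlier inputs and outputs of that device. The constraints that remain are called \emph{time-ordered no-signalling conditions}.

\medskip
With a single pair of devices, security is known in three situations: when the noise vanishes, by Barrett, Colbeck, and Kent \cite{BCK12}; when Eve has no long-term non-classical memory, by Pironio, Masanes, Leverrier, and Ac\'in \cite{PMLA}; and when Eve obeys quantum mechanics, by Vazirani and Vidick \cite{VV}. Whether an efficient, noise-tolerant protocol can be secure under the time-ordered conditions alone is recorded as an open problem in the review of Brunner, Cavalcanti, Pironio, Scarani, and Wehner \cite{BCPSW}; see also \cite{AT,SW}.

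\medskip
We approach this problem from the viewpoint of the multicausal couplings of Acciaio, Kr\v{s}ek, and Pammer \cite{AKP}. There, causality among several processes is expressed through one-step kernels and martingale increments, and further processes are added by gluing along a common one. An attack is an object of a similar kind, as it adds a third party to a causal coupling of Alice and Bob. The paper has three parts, which we now describe.

\medskip
{\bf Causal gluing}

\smallskip
The attacks of Arnon-Friedman and Ta-Shma \cite{AT} and Salwey and Wolf \cite{SW} bias Alice's outputs as a function of her own past. Against interactive protocols we need a bias that depends on the past of \emph{both} parties, which seems to require signalling between the devices. We show that it does not. Fix one sequence of inputs, and take any $[0,1]$-valued martingale in the joint filtration that moves only in a sparse random set of rounds. Then its terminal value, averaged over that set, is the probability of an outcome in a valid attack. The device of replacing a random set of rounds by pure noise is taken from \cite{SW}. A related model in classical cryptography is the $p$-tampering of Austrin, Chung, Mahmoody, Pass, and Seth \cite{ACMPS}.

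\medskip
{\bf Steering of martingales}

\smallskip
A transcript is typically an exponentially rare event, and the martingale has to reveal the key conditionally on it. We turn this rarity to Eve's advantage. A gambler who bets on a rare event, in the manner of Kelly \cite{Kelly}, can move her capital to a prescribed level whenever the event occurs. We show that the martingale can be steered in this way towards the value of the key, unless there is a history from which both values are easy to reach. From such a history the noise makes Alice and Bob disagree, by the reverse hypercontractivity of Mossel, Oleszkiewicz, and Sen \cite{MOS}. The idea that public messages can serve the devices as a channel to Eve appears in the memory attacks of \cite{BCK13}, which concern devices reused in later runs. Our attack takes place within one run and leaves the statistics of the devices unchanged.

\medskip
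{\bf Key agreement}

\smallskip
Our main result, Theorem~\ref{thm:main}, states that if Alice and Bob output bits $K_A$ and $K_B$ with $\P(K_A\neq K_B)\le\delta$, then Eve obtains a bit $E$ with
\[
\P(E\neq K_A)\le C\delta^c .
\]
The constants depend on the noise level, but not on the number of rounds or on the protocol. A key bit on which the parties reliably agree is therefore almost entirely known to Eve.

\medskip
The closest earlier results concern privacy amplification, that is, hashing of Alice's outputs. H\"anggi, Renner, and Wolf \cite{HRW13} and Arnon-Friedman, H\"anggi, and Ta-Shma \cite{AHT} ruled it out under conditions that leave Eve more freedom than the time-ordered ones. Under the time-ordered conditions, \cite{AT} gives Eve an advantage of order $1/T$ after $T$ rounds, and \cite{SW} gives stronger attacks without deciding the question. Bounds on hashing do not apply to two-way discussion, which can produce a key where one-way methods fail; see Maurer \cite{Maurer} and Tan, Lim, and Renner \cite{TLR}. Nor can a bound valid for all hash functions give a guessing probability close to one; see Remark~\ref{rem:main}.

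\medskip
We cover all protocols that eventually disclose their inputs, as in \cite{HRW10}, and all one-way protocols. We do not settle the case of protocols that are interactive and also keep some inputs secret forever.

\medskip
Section~\ref{sec:setting} fixes the model. The gluing theorem is proved in Section~\ref{sec:gluing} and the steering theorem in Section~\ref{sec:steering}. Section~\ref{sec:key} combines the two, and the appendix contains a lemma on noisy bicausal couplings.

\section{Setting and preliminaries}\label{sec:setting}

All alphabets are finite. We fix a number of rounds $T$ and write $a_{1:t}=(a_1,\ldots,a_t)$ and $a=a_{1:T}$. Alice has inputs $x_t$ and outputs $a_t$, and Bob has inputs $y_t$ and outputs $b_t$. Each output alphabet has at least two elements.

\medskip
A \emph{box} is a probability kernel $P_t(a_t,b_t\vert x_t,y_t)$ whose marginals $P^A_t(a_t\vert x_t)$ and $P^B_t(b_t\vert y_t)$ do not depend on the input of the other party. The honest devices implement independent boxes:
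\[
\bP(a,b\vert x,y)\coloneqq\prod_{t=1}^T P_t(a_t,b_t\vert x_t,y_t),\qquad \bP^A(a\vert x)\coloneqq\prod_{t=1}^T P^A_t(a_t\vert x_t).
\]
The following \emph{standing assumption} expresses that they are noisy.

\begin{assumption}\label{ass:noise}
There is $\mu>0$ such that $P_t(a_t,b_t\vert x_t,y_t)\ge\mu$ for all $t$ and all arguments.
\end{assumption}

Note that necessarily $\mu\le1/4$.

\begin{example}\label{ex:PR}
The Popescu--Rohrlich box with error $\varepsilon\in(0,1/2]$ has binary inputs and unbiased binary outputs, which satisfy $a_t\oplus b_t=x_ty_t$ with probability $1-\varepsilon$. It fulfils Assumption~\ref{ass:noise} with $\mu=\varepsilon/2$. More generally, the assumption holds for any box mixed with a positive amount of white noise.
\end{example}

For a family $Q(\,\cdot\,\vert x,y)$ of non-negative measures on output sequences and $u,v\in\{0,\ldots,T\}$, we denote by $Q^{u,v}$ the marginal of $(a_{1:u},b_{1:v})$.

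\begin{definition}\label{def:attack}
\begin{enumerate}[label=(\roman*)]
\item The family $Q$ is \emph{time-ordered} if, for all $u,v$, the marginal $Q^{u,v}$ depends on the inputs only through $(x_{1:u},y_{1:v})$.
\item An \emph{attack} is a pair $(Q_0,Q_1)$ of time-ordered families with $Q_0+Q_1=\bP$.
\end{enumerate}
\end{definition}

Here $Q_e(a,b\vert x,y)$ is the probability that the outputs are $(a,b)$ and that Eve observes $e$. This is the model of \cite{AT,SW}, restricted to two outcomes for Eve. All attacks have the same sum $\bP$, so any collection of them forms a single tripartite no-signalling system in which Eve's input selects the attack. She may thus choose it after the public discussion. We stress that the devices cannot communicate at any time, not even between rounds; see \cite{BPA} for a comparison with weaker conditions.

\begin{remark}
Draw all inputs independently and uniformly. Definition~\ref{def:attack} then says that the inputs after times $u$ and $v$ are independent of all that Alice has seen up to $u$, Bob has seen up to $v$, and Eve has seen. For $u=v$ this is the multicausality condition of \cite{AKP} for the input processes. The additional difficulty here is that the two parties have separate clocks.
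\end{remark}

Throughout, $S$ denotes a random subset of $\{1,\ldots,T\}$ that contains each round independently with probability $\mu$, and $\E_S$ is the average over $S$. By Assumption~\ref{ass:noise},
\begin{equation}\label{eq:split}
P_t=\mu\,P^A_t\otimes P^B_t+(1-\mu)P_t'
\end{equation}
for a box $P'_t$ with the same marginals as $P_t$. We set $P^S_t\coloneqq P^A_t\otimes P^B_t$ for $t\in S$ and $P^S_t\coloneqq P'_t$ for $t\notin S$.

\section{Causal gluing}\label{sec:gluing}

In this section, we turn martingales into attacks. We say that a process $(g_t)_{t=0}^T$ \emph{moves only in $S$} if $g_t=g_{t-1}$ for all $t\notin S$.

\subsection{Martingales in the joint filtration}

Fix inputs $x^\star,y^\star$. Let $\P^\star\coloneqq\bP(\,\cdot\,\vert x^\star,y^\star)$ and $\Fc_t\coloneqq\sigma(a_{1:t},b_{1:t})$.

\begin{theorem}\label{thm:gluing}
For every $S$, let $g^S$ be a $[0,1]$-valued $(\Fc_t)$-martingale under $\P^\star$ that moves only in $S$. Then there is an attack with
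\[
Q_1(a,b\vert x^\star,y^\star)=\E_S\big[g^S_T(a,b)\big]\,\P^\star(a,b).
\]
\end{theorem}

\begin{remark}
For each pair of inputs, the proof concatenates one-step couplings into a bicausal coupling, as in \cite[Lemma A.3]{AKP}. Eve is then attached by conditional independence, as in \cite[Lemma A.5]{AKP}. She is glued along the outputs that each party has received before first deviating from $x^\star$ or $y^\star$. The decomposition \eqref{eq:split} is used only after a deviation, so that at the inputs $(x^\star,y^\star)$ the set $S$ is independent of the outputs.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Write $\sE_{u,v}$ for the conditional expectation under $\P^\star$ given $(a_{1:u},b_{1:v})$. For inputs $x,y$, let $i,j\in\{0,\ldots,T\}$ be maximal with $x_{1:i}=x^\star_{1:i}$ and $y_{1:j}=y^\star_{1:j}$. Define
\begin{gather*}
R^S(a,b\vert x,y)\coloneqq\prod_{t\le i\wedge j}P_t(a_t,b_t\vert x_t,y_t)\prod_{t>i\wedge j}P^S_t(a_t,b_t\vert x_t,y_t),\\
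Q^S_1\coloneqq\sE_{i,j}\big[g^S_T\big]\,R^S,\qquad Q^S_0\coloneqq R^S-Q^S_1,\qquad Q_e\coloneqq\E_S\big[Q^S_e\big].
\end{gather*}
These measures are non-negative, and $Q_0+Q_1=\E_S[R^S]=\bP$ by \eqref{eq:split}. At $(x^\star,y^\star)$ we have $i=j=T$ and $R^S=\P^\star$, which gives the stated formula.

\medskip
The $t$-th factor of $R^S$ is determined by $(x_{1:t},y_{1:t})$, and its marginals are always $P^A_t(\,\cdot\,\vert x_t)$ and $P^B_t(\,\cdot\,\vert y_t)$. Hence $R^S$ is time-ordered. As $i\wedge u$ is a function of $x_{1:u}$ and $j\wedge v$ is a function of $y_{1:v}$, it remains to show that
\[
(Q^S_1)^{u,v}=\sE_{i\wedge u,\,j\wedge v}\big[g^S_T\big]\,(R^S)^{u,v}.
\]
Fix $S,x,y$ and write $R\coloneqq R^S(\,\cdot\,\vert x,y)$. The variable $g^S_T$ is a constant plus the sum of the increments $D\coloneqq g^S_t-g^S_{t-1}$ over $t\in S$. It is therefore enough to prove, for each $t\in S$, that $R$--almost surely
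\begin{equation}\label{eq:key}
\E_R\big[\,\sE_{i,j}[D]\,\big\vert\,a_{1:u},b_{1:v}\big]=\sE_{i\wedge u,\,j\wedge v}[D].
\end{equation}
The rounds are independent under both $\P^\star$ and $R$. Since $D$ is a martingale increment at time $t$, we have for all $u',v'$
\begin{equation}\label{eq:facts}
\sE_{u',v'}[D]=\sE_{u'\wedge t,\,v'\wedge t}[D],\qquad\text{and}\qquad \sE_{u',v'}[D]=0\ \text{ if }u',v'<t.
\end{equation}
By symmetry, we may assume $i\le j$. Then $R$ and $\P^\star$ agree in the rounds $1,\ldots,i$. We distinguish four cases.

\smallskip
\emph{Case 1: $t\le i$.} Here $\sE_{i,j}[D]=D$, which depends only on rounds in which $R$ and $\P^\star$ agree. Both sides of \eqref{eq:key} equal $\sE_{u\wedge t,\,v\wedge t}[D]$.

\smallskip
\emph{Case 2: $t>j$.} Both sides vanish by \eqref{eq:facts}.

\smallskip
\emph{Case 3: $i<t\le j$ and $v\ge t$.} Now $\sE_{i,j}[D]=\sE_{i,t}[D]$ is a function of $(a_{1:i},b_{1:t})$. The only variables integrated out on the left are the $a_s$ with $u<s\le i$. Each is integrated against its conditional law given $b_s$, which is the same under $R$ and $\P^\star$. The result is $\sE_{i\wedge u,\,t}[D]$, and this is the right-hand side because $j\wedge v\ge t$.

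\smallskip
\emph{Case 4: $i<t\le j$ and $v<t$.} The right-hand side vanishes by \eqref{eq:facts}. Since $t\in S$ and $t>i$, the output $b_t$ is independent of all other outputs under $R$. Since $t\le j$, its law is $P^B_t(\,\cdot\,\vert y^\star_t)$. Integrating $\sE_{i,t}[D]$ over $b_t$ against this law gives $\sE_{i,t-1}[D]=0$. As $b_t$ is not among the conditioning variables, the left-hand side vanishes too.
\end{proof}

\subsection{Martingales in the filtration of one party}

A martingale that involves only Alice's side may also depend on her inputs. The following simpler construction is of the type used in \cite{SW}.

\begin{proposition}\label{prop:onesided}
For every $S$, let $g^S_t=g^S_t(x_{1:t},a_{1:t})$ take values in $[0,1]$, move only in $S$, and be a martingale under $\bP^A(\,\cdot\,\vert x)$ for each fixed $x$. Then there is an attack with
\[
Q_1^{T,0}(a\vert x)=\E_S\big[g^S_T(x,a)\big]\,\bP^A(a\vert x).
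\]
\end{proposition}

\begin{proof}
Let $R^S\coloneqq\prod_{t=1}^TP^S_t$, which is time-ordered, and set $Q^S_1\coloneqq g^S_TR^S$ and $Q^S_0\coloneqq R^S-Q^S_1$. For $t\in S$, the output $a_t$ is independent of all other outputs under $R^S$, and $g^S_t-g^S_{t-1}$ has mean zero in $a_t$. Hence $(Q^S_1)^{u,v}=g^S_u\,(R^S)^{u,v}$, so both families are time-ordered. We conclude by averaging over $S$, using $\E_S[R^S]=\bP$ and $(R^S)^{T,0}=\bP^A$.
\end{proof}

\section{Steering of martingales}\label{sec:steering}

Let $(\Omega,(\Fc_t)_{t=0}^T,\P)$ be a finite filtered probability space in which $\Fc_0$ is trivial, $\Fc_T=2^\Omega$, and every point has positive mass. Let $W_0,W_1,d$ be non-negative random variables. In the application, $W_k^2$ is the density of the event that a given transcript occurs with key $k$, and $d$ is the density of the event that it occurs with disagreeing keys. We set
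\[
W\coloneqq\big(W_0^2+W_1^2\big)^{1/2},\qquad Z_t\coloneqq\E[W\vert\Fc_t],\qquad L\coloneqq4\mu^{-3},\qquad\theta(\zeta)\coloneqq(\zeta/2)^{2L}.
\]

\begin{assumption}\label{ass:steering}
We assume that:
\begin{enumerate}[label=(\roman*)]
\item $Z_t\le Z_{t-1}/\mu$ for all $t\in\{1,\ldots,T\}$;
\item for every atom $h$ of any $\Fc_t$, every $w>0$ and every $\zeta\in(0,1]$,
\[
\min_{k\in\{0,1\}}\P(W_k>w\,\vert\,h)\ge\zeta\quad\Longrightarrow\quad\P\big(d>\theta(\zeta)w^2\,\big\vert\,h\big)\ge\theta(\zeta).
\]
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:steering}
There is $N>0$, depending only on $\mu$, with the following property. Under Assumption~\ref{ass:steering}, for every $H\ge2$ there are $[0,1]$-valued martingales $g^S$ with
\begin{equation}\label{eq:form}
g^S_t-g^S_{t-1}=\mathbf 1_{\{t\in S\}}\,\gamma^S_t\,(Z_t-Z_{t-1}),
\end{equation}
where $\gamma^S$ is predictable, such that
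\begin{equation}\label{eq:steer}
\E_S\,\E\big[W_0^2\,g^S_T+W_1^2\,(1-g^S_T)\big]\le\frac{18}{H}\,\E[W^2]+H^N\,\E[d].
\end{equation}
\end{theorem}

\begin{proof}
We may assume $Z_0>0$, and we drop the superscript $S$.

\medskip
\emph{Step 1: phases and targets.} Put
\[
\kappa\coloneqq\mu^2/4,\qquad\Gamma\coloneqq\mu^{-1}(4H^3)^{1/\kappa},\qquad\lambda_j\coloneqq\Gamma^jZ_0,\qquad\sigma_j\coloneqq\inf\{t: Z_t\ge\lambda_j\},\quad j\ge0,
\]
with $\inf\emptyset=\infty$. Then $\sigma_0=0$. On $\{\sigma_j<\infty\}$, Assumption~\ref{ass:steering}(i) gives $Z_{\sigma_j}\le\lambda_j/\mu<\lambda_{j+1}$, so that $\sigma_j<\sigma_{j+1}$. \emph{Phase} $j$ consists of the rounds $t$ with $\sigma_j<t\le\sigma_{j+1}$. Its \emph{target} $k_j$ is the value of $k\in\{0,1\}$ that maximizes
\[
\P\big(W_k>\lambda_j/\sqrt H\,\big\vert\,\Fc_{\sigma_j}\big),
\]
with $k_j=0$ in case of a tie. We denote by $\zeta_j$ the smaller of these two probabilities. None of these objects depends on $S$.

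\medskip
\emph{Step 2: the martingale.} We describe $g_t$ through its odds $o_t\coloneqq g_t/(1-g_t)$, and consider the windows
\[
I_1\coloneqq[H,2H],\qquad I_0\coloneqq[1/(2H),1/H].
\]
Start from a fixed $o_0\in I_{k_0}$. For $t$ in phase $j$, let $s_t$ be $1$, $0$ or $-1$ according to whether $o_{t-1}$ lies below, in, or above $I_{k_j}$. Let $\xi_t\coloneqq Z_t/Z_{t-1}-1$, with $\xi_t\coloneqq0$ if $Z_{t-1}=0$, and define
\[
g_t\coloneqq g_{t-1}+\mathbf 1_{\{t\in S\}}\,s_t\,g_{t-1}(1-g_{t-1})\,\eta_t,\qquad\eta_t\coloneqq\mu\xi_t/4.
\]
As $-1\le\xi_t\le1/\mu-1$, we have $|\eta_t|\le1/4$. Thus $g$ stays in $(0,1)$, and it is of the form \eqref{eq:form}. If $t\in S$ and $s_t=1$, then
\begin{equation}\label{eq:odds}
\frac{o_{t-1}}{o_t}=\frac{1-g_{t-1}\eta_t}{1+(1-g_{t-1})\eta_t}=1-\frac{\eta_t}{1+(1-g_{t-1})\eta_t}\le1-\eta_t+2\eta_t^2.
\end{equation}
If $s_t=-1$, the same bound holds for $o_t/o_{t-1}$, by exchanging $g$ and $1-g$. In both cases the odds change by a factor in $[3/5,5/3]$, so they cannot jump across a window.

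\medskip
\emph{Step 3: a completed phase reaches its target.} In this step we fix $\omega\in\Omega$, so that only $S$ is random. Define
\[
\varphi_k(o)\coloneqq\begin{cases}(\min I_k)/o,&o<\min I_k,\\0,&o\in I_k,\\ o/\max I_k,&o>\max I_k.\end{cases}
\]
Then $\varphi_k>1$ outside $I_k$. Moreover,
\begin{equation}\label{eq:switch}
\varphi_{k'}\le2H^2(1+\varphi_k),\qquad k,k'\in\{0,1\}.
\end{equation}
Indeed, $\varphi_0(o)=Ho\le2H^2\max\{1,\varphi_1(o)\}$ above $I_0$, and $\varphi_0\le\varphi_1$ below $I_0$. The opposite case follows by replacing $o$ with $1/o$.

\smallskip
Suppose that $\sigma_{j+1}<\infty$, and let $t$ belong to phase $j$. A non-negative martingale stays at zero once it gets there, so $Z_{t-1},Z_t>0$. The odds $o_{t-1}$ depend only on $S\cap\{1,\ldots,t-1\}$. Averaging over whether $t\in S$ and using \eqref{eq:odds}, we obtain
\[
\E_S[\varphi_{k_j}(o_t)]\le\big(1-\mu(\eta_t-2\eta_t^2)\big)\,\E_S[\varphi_{k_j}(o_{t-1})].
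\]
For $0<1+\xi\le1/\mu$ we have $\xi-\log(1+\xi)=\int_0^\xi\frac{r}{1+r}\,\mathrm dr\ge\mu\xi^2/2$. Therefore
\[
1-\mu(\eta_t-2\eta_t^2)=1-\kappa\big(\xi_t-\mu\xi_t^2/2\big)\le1-\kappa\log(1+\xi_t)\le(Z_{t-1}/Z_t)^\kappa.
\]
The product of these bounds over the phase is $(Z_{\sigma_j}/Z_{\sigma_{j+1}})^\kappa\le(\mu\Gamma)^{-\kappa}=1/(4H^3)$. Set $u_j\coloneqq\E_S[\varphi_{k_j}(o_{\sigma_{j+1}})]$. Then $u_0=0$, and \eqref{eq:switch} gives $u_j\le(1+u_{j-1})/(2H)$ for $j\ge1$. By induction,
\begin{equation}\label{eq:u}
u_j\le1/H\quad\text{whenever }\sigma_{j+1}<\infty.
\end{equation}

Let $J$ be the largest index with $\sigma_J<\infty$. Let $G_k$ be the event that $k_j=k$ for all $j\ge0$ in $\{J-1,J\}$. If $\omega\in G_k$, then $o_{\sigma_J}\in I_k$ with probability at least $1-1/H$ over $S$. This follows from \eqref{eq:u} and Markov's inequality if $J\ge1$, and from the choice of $o_0$ if $J=0$. When $o_{\sigma_J}\in I_k$, the martingale does not move again, and so $|g_T-k|\le1/H$. Hence $\E_S|g_T-k|\le2/H$ on $G_k$, and the left-hand side of \eqref{eq:steer} is at most
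\begin{equation}\label{eq:goodbad}
\frac2H\,\E[W^2]+B,\qquad\text{where }B\coloneqq\sum_{k\in\{0,1\}}\E\big[W_k^2\,\mathbf 1_{\Omega\setminus G_k}\big].
\end{equation}

\emph{Step 4: the last two targets are rarely wrong.} Outside $G_k$ there is $j\in\{J-1,J\}$ with $k_j=1-k$, and then $W=Z_T<\lambda_{J+1}\le\Gamma^2\lambda_j$. Splitting according to whether $W_{1-k_j}$ exceeds $\lambda_j/\sqrt H$, we find
\[
B\le\sum_{j\ge0}\E\Big[W_{1-k_j}^2\,\mathbf 1_{\{\sigma_j<\infty,\;W\le\Gamma^2\lambda_j\}}\Big]\le\sum_{j\ge0}\lambda_j^2\,\E\Big[\Big(\frac1H+\Gamma^4\zeta_j\Big)\mathbf 1_{\{\sigma_j<\infty\}}\Big].
\]
Let $\zeta\coloneqq1/(H\Gamma^4)$ and $\theta\coloneqq\theta(\zeta)$. Applying Assumption~\ref{ass:steering}(ii) on the event $\{\zeta_j\ge\zeta\}$ shows that
\[
\zeta_j\le\zeta+\theta^{-1}\,\P\big(d>\theta\lambda_j^2/H\,\big\vert\,\Fc_{\sigma_j}\big)\quad\text{on }\{\sigma_j<\infty\}.
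\]
Since $\Gamma^2\ge2$, we have $\sum_j\lambda_j^2\mathbf 1_{\{\lambda_j^2\le r\}}\le2r$ for every $r\ge0$. Together with Doob's inequality, this yields
\begin{align*}
B&\le\frac2H\sum_{j\ge0}\lambda_j^2\,\P\Big(\lambda_j\le\max_tZ_t\Big)+\frac{\Gamma^4}{\theta}\sum_{j\ge0}\lambda_j^2\,\P\Big(\lambda_j^2<\frac{Hd}\theta\Big)\\
&\le\frac4H\,\E\Big[\max_tZ_t^2\Big]+\frac{2H\Gamma^4}{\theta^2}\,\E[d]\le\frac{16}H\,\E[W^2]+\frac{2H\Gamma^4}{\theta^2}\,\E[d].
\end{align*}
The coefficient $2H\Gamma^4\theta^{-2}$ is a constant times a power of $H$, both depending only on $\mu$. As $H\ge2$, it is bounded by $H^N$ for some $N=N(\mu)$. In view of \eqref{eq:goodbad}, this proves \eqref{eq:steer}.
\end{proof}

\section{Key agreement}\label{sec:key}

\subsection{Problem formulation}

In a \emph{protocol}, Alice and Bob hold independent private random tapes, and each uses the boxes in the order $1,\ldots,T$. Before, between and after these uses, they exchange finitely many messages over an authenticated public channel. Finally, they output bits $K_A$ and $K_B$. Every input, message and final bit of a party is a function of that party's tape, its outputs so far, and the messages so far. The list of all messages is the \emph{transcript} $M$.

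\begin{definition}
A protocol \emph{discloses its inputs} if $(x,y)$ is a function of $M$. It is \emph{one-way} if Bob's messages are functions of his tape alone.
\end{definition}

The first class puts no other restriction on the discussion. It allows for advantage distillation, interactive error correction and private randomization. In the second class, the inputs of both parties may stay secret and may depend on earlier outputs.

\medskip
For a transcript $m$, let $\alpha^m_k(x,a)$ be the probability, over Alice's tape, of the following event: when given the outputs $a$ and Bob's messages in $m$, she chooses the inputs $x$, sends her messages in $m$, and outputs $k$. Define $\beta^m_l(y,b)$ in the same way for Bob. Eve chooses an attack $(Q^m_0,Q^m_1)$ for every $m$ and observes a bit $E$. The joint law is
\begin{equation}\label{eq:law}
\P\big(M=m,\,K_A=k,\,K_B=l,\,E=e,\,x,y,a,b\big)=\alpha^m_k(x,a)\,\beta^m_l(y,b)\,Q^m_e(a,b\vert x,y).
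\end{equation}
Summing over $e$ gives the law of the run with honest devices, so the parties cannot detect Eve.

\subsection{Impossibility of key agreement}

\begin{theorem}\label{thm:main}
There are $c,C>0$, depending only on $\mu$, such that the following holds. Consider a protocol that discloses its inputs or is one-way, and let $\delta\in(0,1]$ satisfy $\P(K_A\neq K_B)\le\delta$. Then Eve can choose her attacks so that
\[
\P(E\neq K_A)\le C\delta^c.
\]
\end{theorem}

\begin{remark}\label{rem:main}
$(1)$ It is the agreement of the two parties that reveals the bit. If $K_A=a_1$ in Example~\ref{ex:PR} and only the inputs are published, then Eve guesses $K_A$ with probability at most $1/2+2\varepsilon$; see \cite{HRW13}.

\smallskip
$(2)$ The constants deteriorate as $\mu\to0$, which is consistent with \cite{BCK12}. The theorem concerns one pair of devices and makes no claim about several pairs. It fails when every round has its own pair, by \cite{HRW10,MRCWB}.
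\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be as in Theorem~\ref{thm:steering} and $H\ge2$. We show that for every $m$ with $\P(M=m)>0$ there is an attack with
\begin{equation}\label{eq:perm}
\P(M=m,\,K_A=K_B\neq E)\le\frac{18}H\,\P(M=m)+H^N\,\P(M=m,\,K_A\neq K_B).
\end{equation}
Summing over $m$ then gives $\P(E\neq K_A)\le\delta+18/H+H^N\delta$. The theorem follows with $c\coloneqq1/(N+1)$, $H\coloneqq2\delta^{-c}$ and $C\coloneqq10+2^N$. From now on we fix $m$ and omit it from the notation.

\medskip
\emph{Protocols that disclose their inputs.} Let $(x^\star,y^\star)$ be the inputs determined by $m$. We work under $\P^\star$ with the filtration of Theorem~\ref{thm:gluing}, and regard $\alpha_k=\alpha_k(x^\star,\cdot)$ and $\beta_k=\beta_k(y^\star,\cdot)$ as functions of $a$ and $b$, respectively. Set
\[
W_k\coloneqq(\alpha_k\beta_k)^{1/2},\qquad d\coloneqq\alpha_0\beta_1+\alpha_1\beta_0.
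\]
By \eqref{eq:law}, $\E^\star[W^2]\le\P(M=m)$ and $\E^\star[d]=\P(M=m,K_A\neq K_B)$.

\smallskip
Assumption~\ref{ass:steering}(i) holds because $Z\ge0$ and every outcome of a round has probability at least $\mu$. To verify (ii), suppose that $\P^\star(\alpha_k\beta_k>w^2\vert h)\ge\zeta$ for both $k$. Let $p_k$ and $q_k$ be the largest numbers with
\[
\P^\star(\alpha_k\ge p_k\,\vert\,h)\ge\zeta/2,\qquad\P^\star(\beta_k\ge q_k\,\vert\,h)\ge\zeta/2.
\]
The event $\{\alpha_k>p_k\}\cup\{\beta_k>q_k\}$ has conditional probability less than $\zeta$. It therefore does not cover $\{\alpha_k\beta_k>w^2\}$, which shows that $p_kq_k>w^2$. Consequently $(p_0q_1)(p_1q_0)>w^4$, and $p_kq_{1-k}>w^2$ for some $k$. Lemma~\ref{lem:reverse}, applied to the rounds after $h$, gives
\[
\P^\star(d>w^2\,\vert\,h)\ge\P^\star(\alpha_k\ge p_k,\;\beta_{1-k}\ge q_{1-k}\,\vert\,h)\ge(\zeta/2)^{2L}=\theta(\zeta).
\]
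This implies (ii). Take the martingales of Theorem~\ref{thm:steering} and the attack that Theorem~\ref{thm:gluing} associates with them. By \eqref{eq:law}, the left-hand sides of \eqref{eq:steer} and \eqref{eq:perm} coincide, and \eqref{eq:perm} follows.

\medskip
\emph{One-way protocols.} Condition Bob's tape on producing his messages in $m$, and move the probability of this event from the $\beta_l$ to the $\alpha_k$. Then $\beta_0+\beta_1$ is a product of probability kernels for $y_t$ given $(y_{1:t-1},b_{1:t-1})$. Summing successively over $b_T,y_T,b_{T-1},\ldots,y_1$ shows that every time-ordered $Q$ satisfies
\begin{equation}\label{eq:sumout}
\sum_{y,b}(\beta_0+\beta_1)(y,b)\,Q(a,b\vert x,y)=Q^{T,0}(a\vert x).
\end{equation}

Eve's martingale is not allowed to move when an input is chosen. We therefore introduce a reference law for Alice's inputs under which $Z$ has the same property. Set $V_T\coloneqq\alpha_0+\alpha_1$ and, backwards in time,
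\[
U_t(x_{1:t},a_{1:t-1})\coloneqq\Big(\sum_{a_t}P^A_t(a_t\vert x_t)\,V_t(x_{1:t},a_{1:t})^{1/2}\Big)^2,\qquad V_{t-1}\coloneqq\sum_{x_t}U_t.
\]
Consider an auxiliary experiment with honest boxes. Alice chooses $x_t$ with probability $U_t/V_{t-1}$, or uniformly if $V_{t-1}=0$. Bob chooses his inputs and $K_B$ according to $\beta_0,\beta_1$. Let $\rho_t$ be the product of Alice's first $t$ input probabilities. The law of $(x,a)$ is then $\tilde\P\coloneqq\rho_T\bP^A$. We work on its support, which contains $\{V_T>0\}$, with $\Fc_t\coloneqq\sigma(x_{1:t},a_{1:t})$. Let $r_l(x,a)$ be the conditional probability of $K_B=l$ given $(x,a)$ in this experiment, that is,
\[
r_l(x,a)=\sum_{y,b}\beta_l(y,b)\,\bP(a,b\vert x,y)\big/\bP^A(a\vert x),
\]
and set
\[
W_k\coloneqq(\alpha_k/\rho_T)^{1/2},\qquad d\coloneqq W_0^2\,r_1+W_1^2\,r_0.
\]
By \eqref{eq:law} and \eqref{eq:sumout}, $\tilde\E[W^2]=\P(M=m)$ and $\tilde\E[d]=\P(M=m,K_A\neq K_B)$. By the definition of $U_t$ and $\rho_t$,
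\[
\tilde\E\big[(V_t/\rho_t)^{1/2}\,\big\vert\,\Fc_{t-1},x_t\big]=(U_t/\rho_t)^{1/2}=(V_{t-1}/\rho_{t-1})^{1/2}.
\]
It follows that $Z_t=(V_t/\rho_t)^{1/2}$ and
\begin{equation}\label{eq:noinput}
\tilde\E[Z_t\,\vert\,\Fc_{t-1},x_t]=Z_{t-1}.
\end{equation}
Since $P^A_t\ge\mu$, this gives Assumption~\ref{ass:steering}(i).

\smallskip
To verify (ii), condition the experiment on an atom $h$. It can then be generated by first drawing Bob's past, then alternately a pair of inputs and a pair of outputs, and finally $K_B$. In each step, the marginal law of either party depends only on that party's past. The output steps have all probabilities at least $\mu$, and the other steps are product kernels. Thus Lemma~\ref{lem:reverse} applies. Suppose that $\tilde\P(W_k>w\vert h)\ge\zeta$ for both $k$, and choose $k$ such that $K_B=1-k$ has conditional probability at least $1/2$. Writing $\theta=\theta(\zeta)$, we get
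\[
\tilde\E\big[\mathbf 1_{\{W_k>w\}}\,r_{1-k}\,\big\vert\,h\big]\ge(\zeta/2)^L\ge2\theta.
\]
Hence the event $\{W_k>w,\ r_{1-k}\ge\theta\}$ has conditional probability at least $\theta$. On this event $d>\theta w^2$, which proves (ii).

\smallskip
Take the martingales of Theorem~\ref{thm:steering}. Extend them to all $(x,a)$ by keeping them constant from the first input of $\tilde\P$-probability zero onwards. By \eqref{eq:form} and \eqref{eq:noinput}, they satisfy the hypotheses of Proposition~\ref{prop:onesided}. For the resulting attack, \eqref{eq:law} and \eqref{eq:sumout} show that the left-hand side of \eqref{eq:steer} equals $\P(M=m,E\neq K_A)$. This proves \eqref{eq:perm}.
\end{proof}

We finish by restating the result for key distribution. Here the parties either abort publicly or accept and output keys of a fixed positive length. Such a protocol is \emph{$\varepsilon_{\rm cor}$-correct} if it accepts with different keys with probability at most $\varepsilon_{\rm cor}$. It is \emph{$\varepsilon_{\rm sec}$-secret} if, whatever Eve does, replacing an accepted key of Alice by an independent uniform string changes the joint law of that key, $M$ and $E$ by at most $\varepsilon_{\rm sec}$ in total variation. We write $\varepsilon_{\rm ab}$ for the probability of aborting with the devices $\bP$.

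\begin{corollary}\label{cor:kd}
Consider a key distribution protocol that discloses its inputs, or that is one-way except for a final decision of Bob on whether to abort. Then
\[
\varepsilon_{\rm ab}+2\varepsilon_{\rm sec}+2C(\varepsilon_{\rm cor}+\varepsilon_{\rm ab})^c\ge1.
\]
In particular, at a fixed noise level the three errors cannot all tend to zero, however large $T$ is.
\end{corollary}

\begin{proof}
Let $K_A$ and $K_B$ be the first bits of the keys, defined by any local rule in case of an abort. In the one-way case, omit Bob's decision from the transcript and let Alice compute her key as if he accepted. We may assume $\varepsilon_{\rm cor}+\varepsilon_{\rm ab}<1$, as $C\ge1$. Theorem~\ref{thm:main} applies with any $\delta\in(\varepsilon_{\rm cor}+\varepsilon_{\rm ab},1]$. Together with secrecy, it gives
\[
1-\varepsilon_{\rm ab}-C\delta^c\le\P(\text{accept},\,E=K_A)\le\tfrac12(1-\varepsilon_{\rm ab})+\varepsilon_{\rm sec}.
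\]
The claim follows by letting $\delta$ decrease to $\varepsilon_{\rm cor}+\varepsilon_{\rm ab}$.
\end{proof}

\appendix
\section{Appendix}

For independent steps, a bound of the following type is a consequence of reverse hypercontractivity; see \cite{MOS}. Since we also need adaptive inputs, we include a proof. It combines the entropic formulation of Kamath \cite{Kamath} with the stepwise coupling of Marton \cite{Marton}.

\begin{lemma}\label{lem:reverse}
Let $\pi$ be the law of a finite sequence $(X^1_s,X^2_s)_s$ with values in finite sets, and denote its one-step kernels by $\pi_s$. Assume that, for $i\in\{1,2\}$, the $i$-th marginal $\pi^i_s$ of $\pi_s$ depends only on the past of $X^i$. Assume further that each $\pi_s$ either equals $\pi^1_s\otimes\pi^2_s$ or gives mass at least $\mu$ to every point. Then, for all sets of paths $A^1,A^2$,
\[
\pi(X^1\in A^1,\,X^2\in A^2)\ge\big(\pi(X^1\in A^1)\,\pi(X^2\in A^2)\big)^L,\qquad L=4\mu^{-3}.
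\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is positive. The law $\pi^i$ of $X^i$ has one-step kernels $\pi^i_s$. Let $\nu^i$ be $\pi^i$ conditioned on $A^i$, with one-step kernels $\nu^i_s$. Its relative entropy is $\KL(\nu^i\vert\pi^i)=-\log\pi^i(A^i)$. We claim that for every pair of histories there is a coupling $\gamma_s$ of $\nu^1_s$ and $\nu^2_s$ with
\begin{equation}\label{eq:onestep}
\KL(\gamma_s\vert\pi_s)\le L\big(\KL(\nu^1_s\vert\pi^1_s)+\KL(\nu^2_s\vert\pi^2_s)\big).
\end{equation}
If $\pi_s$ is a product, take $\gamma_s\coloneqq\nu^1_s\otimes\nu^2_s$. Otherwise, let $\Delta\coloneqq\|\nu^1_s-\pi^1_s\|_1+\|\nu^2_s-\pi^2_s\|_1$. By Pinsker's inequality, the right-hand side of \eqref{eq:onestep} is at least $\Delta^2/\mu^3$. If $\Delta>\mu$, then every coupling satisfies $\KL(\gamma_s\vert\pi_s)\le\log(1/\mu)\le\Delta^2/\mu^3$. If $\Delta\le\mu$, take
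\[
\gamma_s\coloneqq\pi_s+(\nu^1_s-\pi^1_s)\otimes\pi^2_s+\pi^1_s\otimes(\nu^2_s-\pi^2_s).
\]
This has the required marginals, and it is non-negative because $\|\gamma_s-\pi_s\|_1\le\Delta\le\mu$. Bounding relative entropy by the $\chi^2$-divergence gives $\KL(\gamma_s\vert\pi_s)\le\Delta^2/\mu$. This proves \eqref{eq:onestep}.

\smallskip
Concatenating the kernels $\gamma_s$ yields a bicausal coupling $\gamma$ of $\nu^1$ and $\nu^2$, since the $i$-th marginal of $\gamma_s$ is the kernel $\nu^i_s$, which depends only on the past of $X^i$. In particular, $\gamma$ is concentrated on $A^1\times A^2$. By Jensen's inequality, the chain rule and \eqref{eq:onestep},
\[
-\log\pi(A^1\times A^2)\le\KL(\gamma\vert\pi)\le L\big(\KL(\nu^1\vert\pi^1)+\KL(\nu^2\vert\pi^2)\big),
\]
which is the assertion.
\end{proof}

\end{document}
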